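# Self-Organized Criticality: The Avalanche Exponent of Activated Random Walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the avalanche exponent of the Activated Random Walk model on $\mathbb Z^d$, at every finite sleep rate, for a family of symmetric spread-out jump distributions with tails of order $|x|^{-d-\alpha}$. The family contains walks of finite variance when $d$ is large, and heavy-tailed walks in every dimension. We prove that the stationary states of large boxes have a local limit. In this limit avalanches are finite, and their size exceeds $n$ with probability asymptotic to a constant times $n^{-1/2}$. This is the exponent $\tau=3/2$ predicted for the Manna class above its upper critical dimension. We also find the scaling function under weak dissipation. The nearest-neighbor case remains open.

## 1 Introduction

The Activated Random Walk (ARW) is a conservative particle system with an absorbing-state phase transition. It is a leading candidate for a universal model of self-organized criticality in the sense of Bak, Tang and Wiesenfeld [BTW87], and its exponents are expected to be those of the Manna class. See [Rol20, LS24] for surveys.

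The purpose of this paper is to compute such an exponent for a system on $\mathbb Z^d$ with symmetric jumps and finite sleep rate.

In the ARW, active particles perform independent rate-one random walks. An active particle that is alone at its site falls asleep at rate $\lambda\in(0,\infty)$, and wakes up when another particle arrives. In the driven version, particles are added to a finite box one at a time and are lost when they leave it. The activity caused by one addition is an *avalanche*.

The stationary state of the driven system is conjectured to have an infinite-volume limit [LS24]. This limit should be critical, with an avalanche size $S$ satisfying $\mathbb P[S>n]\approx n^{1-\tau}$. Above the upper critical dimension, believed to be four for diffusive walks, the predicted value is $\tau=3/2$ [LH03, HP12].

Cabezas, Rolla and Sidoravicius [CRS14] studied the ARW at criticality in two extreme cases, infinite sleep rate and totally asymmetric jumps on $\mathbb Z$. They obtained a critical exponent for a biased one-dimensional system, and pointed to symmetric walks with finite $\lambda$ as a much harder case. The totally asymmetric scaling limit was later found in [CR20]. For the simple symmetric walk on $\mathbb Z$, the stationary density converges to the critical density [HJJ24], there are partial results on the local limit [HRS26], and avalanches are heavy-tailed [HJJM26, JJM26]. We know of no earlier determination of an avalanche exponent for a symmetric ARW on $\mathbb Z^d$ with finite $\lambda$.

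For the deterministic Abelian sandpile, high-dimensional exponents were obtained through uniform spanning forests [Pri00, Hut20]. We use no description of the stationary state of that kind, and argue by induction over scales. As in the lace expansion [HS90], the walk is taken to be spread out. Here this serves only to start the induction.

Section 2 introduces the jump distributions and the basic tools. Section 3 states the theorems and derives them from two propositions. Section 4 proves these propositions and closes with open questions.

## 2 Jump distributions, truncation, and stationarity

We write $|x|$ for the supremum norm, $B^{+s}$ for the $s$-neighborhood of a set $B$, and $\langle f,g\rangle=\sum_xf(x)g(x)$. Let $q=\lambda/(1+\lambda)$.

*Jump distributions.* Fix a smooth function $\psi\ge0$ on $\mathbb R^d$ that is a non-increasing function of the Euclidean norm, is positive at $0$, and vanishes outside the Euclidean unit ball. Let $\psi_\sigma$ be the probability on $\mathbb Z^d$ proportional to $\psi(\cdot/\sigma)$. To make a jump, a particle draws an integer *range* $\sigma$ with
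$$\mathbb P[\sigma>r]=\varepsilon_r:=\min\{1,(L/r)^\alpha\},\qquad r=1,2,\dots,$$
and then a displacement $z$ with law $\psi_\sigma$. The resulting law of $z$ is symmetric and of order $|z|^{-d-\alpha}$ at infinity. It has finite variance exactly when $\alpha>2$. Throughout, we assume
$$0<\alpha\le\min\Big\{\frac d{20000},\ 2+\frac1{500d}\Big\},\qquad L\ge L_0(d,\alpha,\lambda,\psi).\tag{1}$$
The numerical constants have not been optimized.

Put $\kappa=\alpha/(1000d)$, so that $\alpha\le2+\kappa$. Scales such as $r$ are large integers, and we set $w=\lceil r^{1+\kappa}\rceil$. A quantity is *negligible* if it decays faster than every power of the scale. In Sections 2 and 4, the constants $c,C$ and the meaning of "large" do not depend on $L$. Note that $\varepsilon_r\ge r^{-\alpha}$.

*Truncated systems.* Let $V\subset\mathbb Z^d$ be finite and $R\le\infty$. In the *system* $(V,R)$, jumps of range greater than $R$ are killed, and particles arriving outside $V$ are absorbed. The usual driven system is $(V,\infty)$. A configuration $\eta\in\{0,1\}^V$ lists the sleeping particles. An *input* $\xi$ is a finite collection of active particles, and $|\xi|$ is their number.

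We treat one arrival at a time. When a particle arrives at $x\in V$, there are $\eta(x)+1$ particles at $x$. A fresh Bernoulli($q$) coin becomes the new value of $\eta(x)$, and the remaining particles jump. Let $v(x)$ be the total number of arrivals at $x\in\mathbb Z^d$, input included. The *size* of the avalanche is $S=\sum_xv(x)$.

Attaching a sequence of coins and a sequence of jumps to each site gives the site-wise construction of the ARW. The $k$-th coin says whether there is a sleep instruction between jumps $k-1$ and $k$. The following facts are standard [RS12, Rol20].

**Lemma 1 (Abelian property).** *Fix the coins and jumps. Then $v$, the set of jumps used and the final configuration do not depend on the order of the arrivals. The first two increase with $\xi$ and $V$. On any set $\Lambda$, the avalanche coincides with that of $(V\cap\Lambda,R)$ whose input consists of $\xi\mathbf 1_\Lambda$ and the particles that jump into $\Lambda$ from outside.*

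**Lemma 2 (Stationarity [LL21]).** *Starting from the empty configuration, all inputs $\xi\ge\mathbf 1_V$ give the same law $\nu_V^R$ for the final configuration. In particular, $\nu_V^R$ is preserved by every input.*

Indeed, the surplus particles can be moved first, until they disappear. This leaves one active particle per site and fresh instructions. We call an avalanche *stationary* if its initial configuration has law $\nu_V^R$.

*Weights.* Let $Q_r\phi(x)=\mathbb E[\phi(x+z);\sigma\le r]$. A bounded function $\phi>0$ is an *$r$-weight* if $Q_r\phi\le(1-\varepsilon_r/2)\phi$. In a stationary avalanche of $(V,r)$, the mean number of jumps from $x\in V$ equals $\mathbb Ev(x)$. Hence, for an $r$-weight,
$$\mathbb E\langle\phi,v\rangle=\langle\phi,\xi\rangle+\sum_{x\in V}\mathbb Ev(x)\,Q_r\phi(x),\qquad\text{so}\qquad\mathbb E\langle\phi,v\rangle\le2\varepsilon_r^{-1}\langle\phi,\xi\rangle.\tag{2}$$

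For a cube $\Lambda$, the function
$$\phi_\Lambda(x)=\exp\big(-\operatorname{dist}(x,\Lambda)/r^{1+2\kappa/3}\big)$$
is an $r$-weight. To see this, note that $\mathbb E[\sigma^2;\sigma\le r]\le C\varepsilon_rr^{2+\kappa}\log r$. By the symmetry of the jumps, the functions $\exp(\pm x_i/r^{1+2\kappa/3})$ satisfy the required inequality. So does $\phi_\Lambda$, which is a minimum of $1$ and multiples of these functions.

**Lemma 3 (Locality).** *Let $D\ge3w$, $U=[-D,D]^d\subset V$ and $b=D/r^{1+2\kappa/3}$. The stationary systems $(U,r)$ and $(V,r)$ can be coupled so that, except with probability $e^{-b/5}$, they agree on $[-D/3,D/3]^d$ and have the same avalanche from the origin.*

*Proof.* Stabilize $\mathbf 1_U$ and $\mathbf 1_V$ with the same instructions. In the larger system, each site receives at most $1/\varepsilon_r$ arrivals on average. So at most $e^{b/4}$ particles enter $U$, except with probability $|U|\varepsilon_r^{-1}e^{-b/4}$.

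In that case, by Lemma 1, the two configurations differ in $U$ only at sites visited by one stationary avalanche of $(U,r)$. Its input is $\lceil e^{b/4}\rceil$ particles at each site of $U$ within distance $r$ of $U^c$. By (2), it reaches the inner cube with probability at most $C|U|\varepsilon_r^{-1}e^{b/4-2b/3}$.

Again by (2), the avalanche from the origin leaves the inner cube with probability at most $C|U|\varepsilon_r^{-1}e^{-b/3}$. All the prefactors are polynomial in $b$. ∎

Consequently the limit $\nu^r=\lim_{V\uparrow\mathbb Z^d}\nu_V^r$ exists and is translation invariant. Lemma 3 extends to $V=\mathbb Z^d$.

## 3 Avalanches in the critical state

For comparison, here is the strongest earlier result we know on the tail of avalanches for symmetric walks.

**Theorem 1 ([JJM26]).** *For the simple symmetric walk on an interval of length $n$, let $X_n$ be the distance reached by a stationary avalanche from the midpoint. If $m_n\le n/2$ and $m_n/\log n\to\infty$, then $m_n\mathbb P[X_n\ge m_n]\to\infty$.*

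The next three theorems hold under (1). The first one constructs the critical state, and proves a spatially averaged form of the conjecture in [LS24]. Let $V_N=[-N,N]^d$.

**Theorem 2.** *As $r\to\infty$, the measures $\nu^r$ converge weakly to a translation-invariant measure $\nu$. If $f$ is a local function and $\eta$ has law $\nu^\infty_{V_N}$, then*
$$\frac1{|V_N|}\sum_{y\in V_N}f(\eta(y+\cdot))\longrightarrow\nu(f)\quad\text{in probability.}$$

**Theorem 3.** *Add one particle at the origin to a configuration with law $\nu$, and run the ARW on $\mathbb Z^d$ without killing. The avalanche is almost surely finite, and there is $A\in(0,\infty)$ such that*
$$\mathbb P[S>n]\sim\sqrt{\frac{2A}{\pi n}}\qquad\text{as }n\to\infty.$$
*The size of a stationary avalanche of $(V_N,\infty)$ from a uniform site converges in law to $S$.*

Under weak dissipation, the power law is cut off at size $\varepsilon_R^{-2}$, with the scaling function of a nearly critical branching process.

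**Theorem 4.** *Let $S^R$ be the size of the avalanche from the origin in the system $(\mathbb Z^d,R)$, started from $\nu^R$. With the same $A$, for every $u>0$,*
$$\lim_{R\to\infty}\varepsilon_R^{-1}\,\mathbb E\big[1-\exp(-u\varepsilon_R^2S^R)\big]=\sqrt{A^2+2Au}-A.$$

The proofs rest on two propositions. The first says that avalanches of $(V,r)$ are much smaller than the volume $r^d$.

**Proposition 1.** *For large $r$ and $|V|\le r^{2d}$, a stationary avalanche of $(V,r)$ started by one particle satisfies $\mathbb P[S>r^{d/100}(1+t)]\le e^{-t}$ for $1\le t\le r^d$.*

The second says that a particle landing after a long jump finds an almost stationary truncated system, whatever has happened before. We need some terminology.

*Runs.* A *run* of $(V,R)$ with input $\xi$ first stabilizes $\mathbf 1_V$, and then feeds in the particles of $\xi$ in a fixed order. A particle that has jumped but not yet arrived is *in flight*. Its range is known, but its endpoint is drawn only when it lands. We always land a particle of smallest range, taking the most recent one in case of a tie. We feed in a new particle only when none is in flight.

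*Pieces.* Let $r\le R$. After $\mathbf 1_V$ has been stabilized, call a time *$r$-quiet* if no particle of range at most $r$ is in flight. The evolution between consecutive $r$-quiet times is an *$r$-piece*. It is an avalanche of $(V,r)$ from a single site $y$, in which the longer jumps are set aside. The site $y$ is either prescribed by $\xi$ or drawn from a *landing law* $\gamma=\psi_\sigma(\cdot-x)$, with $x\in V$ and $\sigma>r$.

The *record* of a piece lists everything that happens in it, except for the ranges of the jumps set aside. Let $P_{\eta,y}$ be the law of the record, given the configuration $\eta$ and the starting site $y$.

*Cells.* Partition $\mathbb Z^d$ into *$r$-cells* $rx+[0,r)^d$. The *window* of a cell $B$ is $W_B=B^{+3w}$. For $y\in B$, let $\bar P_y$ be the law of the record of a stationary avalanche of $(V\cap W_B,r)$ from $y$. Replacing the subscript $y$ by $B$ means averaging over $y\in B$. Expectations are denoted by $E$ and $\bar E$.

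To each cell $B$ we assign deterministic *test functions* of two kinds:

- functions $g$ of a record, with $|g|\le1$;
- functions $F$ of the configuration in $B^{+w}$ that change by at most $r^{-3d/4}$ when one site is changed.

The cell is *regular* for $\eta$ if all its test functions satisfy
$$|F(\eta)-\nu^r_{V\cap W_B}(F)|\le r^{-d/6},\qquad|E_{\eta,B}\,g-\bar E_B\,g|\le r^{-d/6},\tag{3}$$
and moreover
$$P_{\eta,B}[\text{the piece visits }D]\le r^{-d/6}\quad\text{for every set $D$ with }|D|\le r^{d/2}.\tag{4}$$
Cells whose window misses $V$ are always regular.

**Proposition 2.** *Fix $a\ge d$ and let $r$ be large. Consider a run with $R\ge r$ and $|V|,|\xi|\le r^a$, with at most $r^a$ test functions per cell. For every integer $t\ge1$, the probability that there are $t$ cells with disjoint windows, each irregular at some $r$-quiet time, is at most $\exp(-tr^{d/200})+\exp(-r^{2a})$.*

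We will mostly apply (3) to landing laws. These satisfy
$$r^d\max_B\gamma\le C\gamma(B^{+3r}).$$
Indeed, let $y\in B$ attain the maximum. If $y$ is at Euclidean distance at least $2r$ from the center $x$ of $\gamma$, then $\gamma\ge\gamma(y)$ on a ball of radius $r$ touching $y$. Otherwise, $\gamma\ge\gamma(y)/2$ on a ball of radius $cr$ around $x$.

Now let $\phi>0$ vary by a factor at most $e$ over distance $4r$. Suppose that $|g|\le\phi(y)$ on records starting at $y$, and that $g=0$ on records starting in irregular cells. Using the test functions $g\gamma(y)/(\max_B\gamma\,\max_B\phi)$ and summing over cells, we get
$$\Big|\sum_y\gamma(y)\big(E_{\eta,y}\,g-\bar E_y\,g\big)\Big|\le Cr^{-d/6}\langle\gamma,\phi\rangle.\tag{5}$$
Every application involves only polynomially many test functions per cell, and we include them without further mention.

**Proof of Theorem 2.** Let $r^2\le N\le r^4$. Call a cell *inner* if its window lies in $V_N$. Inner cells cover all but a fraction $Cw/N$ of $V_N$. In each of them, take $F$ to be the average of $f(\eta(y+\cdot))$ over $y\in B$. By Proposition 2 and Lemma 3, the average in the statement equals $\nu^r(f)+O(r^{-1/6})$, except with negligible probability.

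If $r\le r'\le r^2$, the value $N=r^4$ is allowed for both scales. Hence $|\nu^r(f)-\nu^{r'}(f)|\le Cr^{-1/6}$. These errors are summable along $r,r^2,r^4,\dots$, and both claims follow. ∎

**Proof of Theorems 3 and 4.** We compare an avalanche with a branching process whose individuals are $r$-pieces.

Let $S_r$ and $K_r$ be the size and the number of killed jumps of a stationary avalanche of $([-3w,3w]^d,r)$ from the origin. Let $0<h\le1$, $R\ge r$ and $\beta=\varepsilon_R/\varepsilon_r$, where $\varepsilon_\infty=0$. By continuity there is $m=m_r(h,R)\in[0,1]$ such that
$$1-m=\mathbb E\big[e^{-hS_r}(1-(1-\beta)m)^{K_r}\big].\tag{6}$$
Let $M_N(h,R)=1-\mathbb Ee^{-hS}$ for a stationary avalanche of $(V_N,R)$ from a uniform site. With $b=\lceil10d/\min\{1,\alpha\}\rceil$, we claim that
$$|M_N(h,R)-m_r(h,R)|\le Cr^{-d/6}/h\qquad\text{for }r^b\le N\le r^{2b}.\tag{7}$$

We may assume $h\ge r^{-d/6}$. After $i$ pieces, let $T_i$ be the number of arrivals so far and $k_i$ the number of particles in flight, with $k_0=1$. The process $X_i=e^{-hT_i}(1-m)^{k_i}$ starts at $1-m$ and ends at $e^{-hS}$. While $k_i\ge1$,
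$$\mathbb E[X_{i+1}-X_i\mid\mathcal F_i]=e^{-hT_i}(1-m)^{k_i-1}\big(\mathbb E[g\mid\mathcal F_i]-(1-m)\big),$$
where $g$ is the integrand of (6) evaluated on the next piece.

Call a step *exceptional* if some cell is irregular, if the landing range exceeds $N$, or if the piece starts outside the inner cells. By (3), (5) and Lemma 3, the last factor is bounded in absolute value by $Cr^{-d/6}$ plus twice the conditional probability of an exceptional step. Since $T_i\ge i$, the terms $Cr^{-d/6}$ contribute at most $Cr^{-d/6}/h$ in total.

Steps with $T_i>r^d$ contribute a negligible amount. An exceptional step with $T_i\le r^d$ requires one of the following:

- an irregular cell;
- a starting site within $3r^d\sqrt N$ of the boundary;
- a range above $\sqrt N$ among the first $2r^d$ jumps.

These events have total probability at most $r^{-d}$, which proves (7).

Let $M(h)=1-\mathbb Ee^{-hS}$ for the avalanche of Theorem 3, with $e^{-\infty}=0$. Truncating the number and the ranges of the jumps approximates $\mathbb E[e^{-hS}\mid\eta]$ by local functions, uniformly in $\eta$. So $M_N(h,\infty)\to M(h)$ by Theorem 2. Applying (7) along $r,r^2,r^4,\dots$ gives
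$$|M(h)-m_r(h,\infty)|\le Cr^{-d/6}/h.\tag{8}$$

It remains to solve (6). Put $J=r^{0.011d}$. We use three facts.

1. We have $S_r,K_r\le J$ except with negligible probability, by Proposition 1 and $K_r\le S_r+1$. Each moment of $S_r$ is at most polynomial in $r$, because every jump is killed with probability $\varepsilon_r$.
2. Up to negligible errors, $\mathbb EK_r=1$ and $\mathbb ES_r=1/\varepsilon_r$. This follows from stationarity, since absorption is negligible by (2).
3. We have $\mathbb P[K_r\ge2]\ge cr^{-2\alpha}$. Indeed, stationarity gives $\mathbb P[\eta(0)=1]\ge q\,\mathbb P[\eta(0)=0]$. If $\eta(0)=1$, both particles are killed at once with probability $(1-q)\varepsilon_r^2$.

Suppose $r^{-d/10}\le h\le r^{-d/20}$ and $\varepsilon_R\le C\sqrt h$. With $x=(1-\beta)m$, equation (6) reads, up to a negligible error,
$$\mathbb E\big[(1-e^{-hS_r})(1-x)^{K_r}\big]=\beta m+\mathbb E\big[(1-x)^{K_r}-1+K_rx\big].$$
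The last integrand is non-negative, and is at least $x^2$ when $K_r\ge2$. So $x^2\le Chr^{3\alpha}$, and $Jx$, $Jh$ and $\beta$ are all at most $r^{-d/100}$. Expanding both sides and dividing by $\mathbb ES_r$, we obtain
$$h=\Big(\varepsilon_Rm+\frac{m^2}{2A_r}\Big)\big(1+O(r^{-d/100})\big),\qquad A_r=\frac{\mathbb ES_r}{\mathbb E[K_r(K_r-1)]}\ge\frac1{2J}.\tag{9}$$

Take $R=\infty$. Since $r^{-d/6}h^{-3/2}J^{1/2}\le r^{-d/100}$, (8) and (9) give
$$M(h)=\sqrt{2A_rh}\,\big(1+O(r^{-d/100})\big).$$
If $r\le r'\le r^2$, the value $h=r^{-d/10}$ is allowed for both scales, so $A_{r'}/A_r=1+O(r^{-d/100})$. Therefore $A_r\to A\in(0,\infty)$, and $M(h)\sim\sqrt{2Ah}$ as $h\to0$. In particular $S<\infty$ almost surely. Karamata's Tauberian theorem gives the tail, and $M_N(\cdot,\infty)\to M$ gives the convergence in law. This proves Theorem 3.

For Theorem 4, take $h=u\varepsilon_R^2$, $r=\lceil h^{-12/d}\rceil$ and $N=r^b$. Then $r\le R$ and $R^2/N\le r^{-d}$. By Lemma 3 at scale $R$, we have $M_N(h,R)=1-\mathbb Ee^{-hS^R}+O(r^{-d})$. The error in (7) is $O(h)=o(\varepsilon_R)$, and solving (9) gives the limit. ∎

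## 4 Induction over scales

The two propositions are proved together, because each one helps to establish the other.

If avalanches at scale $r$ are small, then no single instruction has much influence, and $\nu_V^r$ satisfies a concentration inequality. The rest of a larger system can act on a window in relatively few ways, since long jumps land according to smooth laws and the effect of short ones decays away from the boundary. So concentration survives in the larger system, and cells are regular.

Conversely, if cells are regular, a piece releases almost no sleeping particles on average. An avalanche at a much larger scale $s$ loses a fraction $\varepsilon_s$ of its jumps and cannot replace them. It must therefore be small.

To close this loop we need two further statements. One confines chains of short jumps. The other prevents avalanches from many sites from passing through the same point.

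The three statements below concern stationary avalanches of $(V,r)$. They are required for all $|V|\le r^{2d}$, all $|\xi|\le r^{8d}$ and all cubes $\Lambda$, with $\phi=\phi_\Lambda$. Put $t_r=r^{4\kappa d}=r^{\alpha/250}$.

**(I$_r$)** For $1\le t\le r^d$, we have $\mathbb P\big[\langle\phi,v\rangle>r^{d/100}(\langle\phi,\xi\rangle+t)\big]\le e^{-t}$.

**(II$_r$)** Let $s=\lfloor r^{1/10}\rfloor$, and join two sites if the avalanche contains a jump of range at most $s$ between them. If $\langle\phi,\xi\rangle\le t_r$, then, except with probability $e^{-t_r}$, every component meeting $\Lambda$ has diameter at most $r/2$ and receives at most $s^{0.03d}$ arrivals.

**(III$_r$)** There are sets $\mathcal T_\eta$ of records such that
$$\int P_{\eta,y}[\mathcal T_\eta]\,\nu_V^r(d\eta)\ge1-r^{-d}\ \text{ for all }y,\qquad\sum_yP_{\eta,y}[\mathcal T_\eta,\ z\text{ is visited}]\le r^{d/4}\ \text{ for all }\eta,z.$$

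Proposition 1 is (I$_r$) with $\Lambda$ large. We first draw the consequences of these statements, and then prove them by induction.

**Lemma 4.** *Assume* (I$_r$) *and let $|U|\le(8w)^d$. If $F$ changes by at most $r^{-3d/4}$ when one site is changed, then*
$$\nu_U^r\big[|F-\nu_U^r(F)|>r^{-d/5}\big]\le\exp(-r^{d/100}).$$

*Proof.* Stabilize $\mathbf 1_U$, revealing at each arrival the coin and the resulting jumps. This defines a filtration $(\mathcal F_i)$. There are at most $r^{1.01d}$ steps, except with probability $e^{-r^d}$.

Let $J=r^{0.03d}$. Let $Y(\eta)$ be the sum, over inputs of at most two particles in $U$, of the probability that the avalanche in $\eta$ has size greater than $J$. We evaluate $F$ and $Y$ at the final configuration. By (I$_r$) and Doob's inequality, $\mathbb E[Y\mid\mathcal F_i]\le1/|U|$ for all $i$, except with probability $C|U|^3\exp(-r^{0.015d})$. Stop if this bound fails.

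Suppose the next arrival is at $x\in U$. Let $O$ be the outcome in which the coin is $0$ and all jumps are killed. It has probability at least $(1-q)\varepsilon_r^2$. Any other outcome leaves at most two additional particles, one of which may be asleep at $x$.

Couple the two continuations by postponing the arrivals of the additional particles to the end. An additional sleeper produces one additional jump when $x$ is next visited, and we postpone that arrival too. The final configurations then differ only at $x$ and on an avalanche of at most two particles, added to the final configuration that follows $O$. The expected number of differences is at most
$$1+J+|U|\,\mathbb E[Y\mid\mathcal F_i,O]\le1+J+C\varepsilon_r^{-2}\le2J.$$

So the stopped martingale $\mathbb E[F\mid\mathcal F_i]$ has increments at most $4r^{-0.72d}$. By Azuma's inequality, it moves by more than $r^{-d/5}$ in $r^{1.01d}$ steps with probability at most $2\exp(-r^{0.03d}/32)$. ∎

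We next control the action of a large system on a window. On an interval, [JJM26] does this by a union bound over the inflows at the two endpoints. Here the inflows are far too many to enumerate, and we use the soft local times of Popov and Teixeira [PT15] to reduce their number.

**Lemma 5.** *A run as in Proposition 2 can be constructed together with an event $H$ and, for each cell $B$, an event $H_B$ and at most $\exp(r^{3\kappa d})$ "comparison avalanches", with the following properties.*

1. *We have $\mathbb P[H^c]\le\exp(-r^{2a})$ and $\mathbb P[H_B^c]\le\exp(-r^{d/2})$. The objects attached to cells with disjoint windows are independent.*
2. *Each comparison avalanche is a stationary avalanche of $(V\cap W_B,r)$ with an independent input $\xi'$. For $t_r\le t\le r^d$, we have $|\xi'|\le r^{8d}$ and $\langle\phi_{B^{+w}},\xi'\rangle\le t$, except with probability $e^{-t}$.*
3. *On $H\cap H_B$, for every $r$-quiet time, some comparison avalanche has two properties in $B^{+2w}$. It visits every site where its initial configuration differs from the current one, and it uses all the coins and jumps used by the next $r$-piece.*

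*Proof.* Attach to each site $y$ its coins, its jumps, and an independent unit-rate Poisson counting process $\Pi_y$. The endpoints of jumps of range greater than $r$ are generated as follows. Start with $G\equiv0$. To land a particle with law $\gamma$, add $\zeta\gamma$ to $G$, where $\zeta$ is the least number for which some $\Pi_y(G(y))$ increases. Land the particle at that $y$.

By [PT15, Section 4], this gives the correct law, and the successive values of $\zeta$ are independent standard exponentials. The number of such landings at $y$ is always $\Pi_y(G(y))$.

Each jump removes its particle with probability at least $r^{-5a}$, because a range above $r^{2a}$ is unlikely to land in $V$. Let $H$ be the event that there are at most $r^{8a}$ jumps and that the values of $\zeta$ sum to at most $2r^{8a}$. Chernoff bounds give the estimate on $\mathbb P[H^c]$.

On $H$, the function $G$ is always the restriction of a smooth function whose derivatives of order $j$ are at most $C_jr^{8a-j}$. Cut $W_B$ into at most $Cr^{2\kappa d}$ boxes of side at most $r^{1-\kappa}$. On each box, a Taylor polynomial of fixed degree $\lceil(8a+4d)/\kappa\rceil$, with coefficients rounded to polynomial precision, approximates $G$ within $r^{-3d}$. Hence there is a deterministic family of at most $\exp(Cr^{2\kappa d}\log r)$ functions $G^-\ge0$ such that, at any time, one of them satisfies
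$$G^-\le G\le G^+:=G^-+r^{-2d}\quad\text{on }W_B.$$

Comparison avalanches are indexed by $G^-$, an integer $0\le i\le|\xi|$ and a site $y\in W_B$. Let $\xi_i$ consist of the first $i$ particles of $\xi$. In the system $(V\cap W_B,r)$, first stabilize the *base input* $(\mathbf 1_V+\xi_i+\Pi(G^-))\mathbf 1_{W_B}$. The comparison avalanche is the one then caused by
$$\xi'=\big(\Pi(G^+)-\Pi(G^-)\big)\mathbf 1_{W_B}+\delta_y+r^{5d}\,\mathbf 1_{B^{+2w}\setminus B^{+(2w-r)}}.$$
The first term, which we call the *gap*, has a Poisson total of mean at most $1$. The last term has negligible $\phi_{B^{+w}}$-weight. Together with Lemma 2, this gives property 2.

Let $\phi'=\phi_{B^{+2w}}$. Let $H_B$ be the event that every gap has at most $r^d$ particles and that, for every $x\in W_B$ and every interval $I\subset[1,r^{8a}]$, the jumps $(\sigma_j,z_j)$ attached to $x$ satisfy
$$\sum_{j\in I}\phi'(x+z_j)\mathbf 1_{\sigma_j\le r}\le\phi'(x)\big((1-\varepsilon_r/4)|I|+r^d\big).$$
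By Hoeffding's inequality, each of these bounds fails with probability at most $\exp(-c\varepsilon_rr^d)$. All objects attached to $B$ depend only on the randomness in $W_B$, so property 1 holds.

Now take an $r$-quiet time, with the corresponding $G^-$ and $i$. Let $y$ be the start of the next piece if it lies in $W_B$, and arbitrary otherwise. By Lemma 1, at this quiet time and the next, the arrival counts in $W_B$ are those of $(V\cap W_B,r)$ with the base input plus a surplus. The surplus consists of part of the gap, possibly $\delta_y$, and at most $r^{8a}$ particles within distance $r$ of $W_B^c$.

Let $u$ be the avalanche caused by either surplus. In it, a site $x$ makes at most $u(x)+1$ consecutive jumps. On $H\cap H_B$ we therefore have
$$\langle\phi',u\rangle\le r^d+2+(1-\varepsilon_r/4)\langle\phi',u\rangle+|W_B|(r^d+1).$$
So $\langle\phi',u\rangle\le r^{5d}$, and at most $r^{5d}$ particles of this avalanche enter $B^{+2w}$. By Lemma 1, $u$ is dominated on $B^{+2w}$ by the comparison avalanche. This is property 3. ∎

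**Lemma 6.** *Statements* (I$_r$) *and* (III$_r$) *imply Proposition 2 at scale $r$.*

*Proof.* Fix a cell $B$, and put $U=V\cap W_B$ and $\Lambda=B^{+w}$. The function $\eta\mapsto E_{\eta,B}\,g$ need not have a small Lipschitz constant, so we replace it by one that does.

For $0\le g\le1$, let $F_g(\eta)$ be the supremum of $\int g\,dm$ over measures $m\le P_{\eta,B}$ that are carried by records staying in $\Lambda$ and satisfy
$$m[z\text{ is visited}]\le r^{-3d/4}\quad\text{for all }z.$$
This depends only on $\eta$ in $\Lambda$, and is the same for $V$ and $U$. Changing $\eta(z)$ changes $F_g$ by at most $r^{-3d/4}$, since the records that visit $z$ can be discarded and the others keep their probabilities. By (III$_r$), and by (2) for the probability of leaving $\Lambda$,
$$\nu_U^r(F_g)\ge\bar E_B\,g-2r^{-d}.$$

Apply Lemma 4 to the test functions $F$, to $F_1$, and to $F_{(1\pm g)/2}$ for each test function $g$. Do so in the initial configuration of every comparison avalanche. Also apply (I$_r$) with $t=r^{d/100}$, to see that each of these avalanches visits at most $2r^{0.02d}$ sites of $\Lambda$. These conclusions and $H_B$ all hold except with probability $\exp(-r^{d/100}/2)$, independently over disjoint windows.

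If they hold and $H$ occurs, then at every $r$-quiet time all these functions are within $2r^{-d/5}$ of their means. Therefore
$$E_{\eta,B}\tfrac{1\pm g}2\ge F_{(1\pm g)/2}(\eta)\ge\bar E_B\tfrac{1\pm g}2-3r^{-d/5},$$
which gives (3). Similarly, $F_1(\eta)\ge1-3r^{-d/5}$ shows that a set $D$ is visited with probability at most $3r^{-d/5}+|D|r^{-3d/4}$. This gives (4).

At most $r^{a+d}$ windows meet $V$. A union bound over $t$-tuples of them finishes the proof. ∎

Given a scale $\ell$, put
$$\rho=\ell^{10},\qquad J=\ell^{0.03d}.$$
An $\ell$-piece is *small* if it has at most $J$ arrivals and diameter at most $\rho/2$. A $\rho$-cell is *bad* if it is ever visited by an $\ell$-piece that is not small.

**Lemma 7.** *Assume* (II$_\rho$). *In a run with $R\ge\rho$ and $|V|,|\xi|\le\rho^a$, the probability that there are $t$ bad cells with disjoint windows is at most $\exp(-t\,t_\rho/2)+\exp(-\rho^{2a})$.*

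*Proof.* Use Lemma 5 at scale $\rho$, and apply (II$_\rho$) with $\Lambda=B^{+w}$ to all comparison avalanches of a cell $B$. Together with $H_B$, this fails with probability at most $3\exp(\rho^{3\kappa d}-t_\rho)$.

Suppose that it succeeds and that $H$ occurs. An $\ell$-piece visiting $x\in B$ is part of a $\rho$-piece, so its jumps from $B^{+2w}$ belong to one comparison avalanche. The component of $x$ in that avalanche lies well inside $B^{+2w}$. Since the piece is connected by its own jumps, it is contained in this component, and hence is small. Conclude by independence and a union bound. ∎

The next lemma passes from one scale to a larger one.

**Lemma 8.** *Fix $a$, and assume the three statements at scales $\ell$ and $\rho$. Let $\rho\le s\le\ell^a$, with $\varepsilon:=\varepsilon_s\ge\ell^{-d/10}$. Consider a run with $R\ge s$ and $|V|,|\xi|\le\ell^a$. Let $v$ be the whole avalanche if $R=s$, or else the $s$-piece with a given index, in which case $\xi$ below stands for its first particle. Let $1\le t\le\ell^a$.*

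*(a) If $\phi\le1$ is an $s$-weight that varies by a factor at most $e$ over distance $\rho$, then*
$$\mathbb P\big[\langle\phi,v\rangle>\ell^{12d}(\langle\phi,\xi\rangle+t)\big]\le e^{-t}.$$

*(b) The probability that the given $s$-piece has size greater than $C\varepsilon^{-2}J^2t$, while all $\ell$-pieces have size at most $J$, is at most $2e^{-t}+2\exp(-\ell^{d/200})$.*

*Proof.* Let $\Delta$ be the decrease of $\langle\phi,\eta\rangle$ during the avalanche. Let $x_j$ be the origin of its $j$-th jump. Let $Y_j$ be the value of $\phi$ at the endpoint, or $0$ if the range exceeds $s$. Then
$$\sum_jY_j=\langle\phi,v\rangle-\langle\phi,\xi\rangle,\qquad\sum_j\phi(x_j)\le\langle\phi,v\rangle+\Delta.$$
Reveal the jumps in the order in which they are made. Since $0\le Y_j\le1$ has conditional mean at most $(1-\varepsilon/2)\phi(x_j)$, the process $\exp\big(\frac\varepsilon4\sum_j(Y_j-(1-\frac\varepsilon4)\phi(x_j))\big)$ is a supermartingale. So for any $u\ge1$, except with probability $e^{-u}$,
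$$\tfrac\varepsilon4\langle\phi,v\rangle\le\langle\phi,\xi\rangle+\max\{\Delta,0\}+4u/\varepsilon.\tag{10}$$

To bound $\Delta$, we return to the filtration of the run. Fix a finite union $Z$ of $\rho$-cells. Let $y_i$ be the start of the $i$-th $\ell$-piece of the avalanche. If that piece is small, let $\Delta_i$ be the decrease of $\sum_{x\notin Z^{+\rho}}\phi(x)\eta(x)$ during it. Otherwise let $\Delta_i=0$. Then $|\Delta_i|\le eJ\phi(y_i)$, and $\Delta_i=0$ if $y_i\in Z$. As $Z$ varies, this defines at most $2^{3^d}$ functions on the records starting in a given $\ell$-cell.

Under $\bar P_y$, the decrease has mean zero by stationarity. By (I$_\ell$), restricting to small pieces changes this mean by a negligible multiple of $\phi(y)$. The diameter condition is automatic under $\bar P_y$. So, as long as all $\ell$-cells outside $Z$ are regular, (5) shows that a piece with landing law $\gamma$ satisfies
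$$\mathbb E[\Delta_i\mid\text{past}]\le CJ\ell^{-d/6}\langle\gamma,\phi\rangle\le\tfrac\varepsilon{16}\langle\gamma,\phi\rangle.$$
Also $\mathbb E[\Delta_i^2\mid\text{past}]\le CJ^2\langle\gamma,\phi\rangle$. Hence, with $\theta=c\varepsilon/J^2$, the process
$$\exp\Big(\theta\sum_i\big(\Delta_i-\tfrac\varepsilon8\phi(y_i)\big)\Big)$$
is a supermartingale until regularity fails outside $Z$. Here the sum omits the pieces started by $\xi$, whose $\Delta_i$ add up to at most $eJ\langle\phi,\xi\rangle$.

Consider the event that $Z$ contains all bad $\rho$-cells and all $\ell$-cells that are irregular at some $\ell$-quiet time. On this event, every piece that is not small stays in $Z$. Thus, on this event and except with probability $e^{-u}$,
$$\Delta\le|Z^{+\rho}|+eJ\langle\phi,\xi\rangle+\tfrac\varepsilon8\langle\phi,v\rangle+u/\theta.$$
Combined with (10), this gives
$$\langle\phi,v\rangle\le C\varepsilon^{-2}\big(|Z^{+\rho}|+J\langle\phi,\xi\rangle+J^2u\big).\tag{11}$$

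Apply Lemmas 6 and 7 to maximal families of irregular cells and of bad cells with disjoint windows. Except with probability $e^{-t}/2$, the event above holds for some $Z$ made of at most $Ct\rho^{\kappa d}$ cells, chosen among polynomially many. There are at most $\exp(t\ell^d)$ such sets, and each has $|Z^{+\rho}|\le t\ell^{11d}$. A union bound with $u=2t\ell^d$ proves (a).

For (b), take $\phi=1$, $Z=\emptyset$ and $u=t$, and omit the diameter condition from the definition of $\Delta_i$. That condition was used only to control $\phi$ and $Z$. The claim follows from (11) and Lemma 6. ∎

**Proof of Propositions 1 and 2.** By Lemma 6, it suffices to prove the three statements for all large $r$. If $r\le L$, every jump is killed and $v=\xi$, so they are immediate.

We will deduce them at scale $r$ from their validity at scales in $[r^\delta,r)$, where $\delta=\delta(d,\alpha)>0$. The deduction works for $r$ above a threshold that does not depend on $L$. Taking $L_0$ above this threshold completes the induction. All runs below have size polynomial in each of the scales used, with exponents depending only on $d$ and $\alpha$.

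*Proof of* (I$_r$). Apply Lemma 8(a) with $R=s=r$ and $\ell=\lfloor r^{1/1200}\rfloor$. Condition (1) gives $\varepsilon_r\ge\ell^{-d/10}$, and $\ell^{12d}\le r^{d/100}$.

*Proof of* (II$_r$). Let $s=\lfloor r^{1/10}\rfloor$ and $\ell_1=\lceil s^{10\alpha/d}\rceil$. Then
$$\varepsilon_s\ge\ell_1^{-d/10},\qquad t_r\sim s^{\alpha/25},\qquad\ell_1^{d/200}\ge s^{\alpha/20}.$$
We discard finitely many events, each of probability at most $e^{-2t_r}$ times a power of $r$. The first is that the number of pieces exceeds the polynomial bound in the event $H$ of Lemma 5.

By Lemma 8(a), applied from scale $\lfloor\ell_1^{1/1200}\rfloor$ to scale $\ell_1$ with $\phi=1$ and $t=\ell_1^{d/100}$, all $\ell_1$-pieces have size at most $\ell_1^{0.03d}$. Now apply Lemma 8(b) from scale $\ell_1$ to scale $s$, with $t=2t_r$. It shows that all $s$-pieces have size at most $Cs^{2.6\alpha}t_r\le s^{3\alpha}$, and hence diameter at most $s^{3\alpha+1}$.

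By Lemma 6, all $s$-cells are regular at all $s$-quiet times. By (I$_r$), we have $\langle\phi,v\rangle\le s^{d/8}$. Note that $\phi\ge1/e$ on $\Lambda^{+2r}$.

*Mark* an $s$-piece starting in $\Lambda^{+r}$ if it is started by $\xi$, or if it visits a site of $\Lambda^{+2r}$ visited by an earlier piece. There are at most $et_r$ pieces of the first kind. As long as the cells are regular and at most $s^{d/2}$ sites of $\Lambda^{+2r}$ have been visited, (4) shows that a piece with landing law $\gamma$ is marked with conditional probability at most $Cs^{-d/6}\langle\gamma,\phi\rangle$. Until then,
$$\exp\Big(\sum_i\big(\mathbf 1_{\text{piece $i$ is marked}}-C's^{-d/6}\phi(y_i)\big)\Big)$$
is a supermartingale, the sum being over pieces started by landings at sites $y_i$. Since $\sum_i\phi(y_i)\le s^{d/8}$, there are at most $5t_r$ marked pieces in all, except with probability $e^{-2t_r}$.

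Group the pieces starting in $\Lambda^{+r}$ into clusters, linking two pieces when they share a site. Unmarked pieces are pairwise disjoint. So a shortest chain in a cluster has at most $10t_r+1$ pieces, and a cluster has at most $Ct_rs^{3\alpha}$ pieces. Its diameter is therefore at most $Ct_rs^{3\alpha+1}\le r/4$, and it has at most $Ct_rs^{6\alpha}\le s^{0.03d}$ arrivals.

A cluster meeting $\Lambda$ cannot be reached by a piece starting outside $\Lambda^{+r}$. It is thus a whole component, which proves (II$_r$).

*Proof of* (III$_r$). Take $\ell=\lfloor r^{1/1200}\rfloor$ and $\varepsilon=\varepsilon_r$. Let $\mathcal T_\eta$ be the set of records in which all $\ell$-pieces are small and all $\ell$-cells are regular at all $\ell$-quiet times. The first inequality in (III$_r$) follows from Lemmas 6 and 7 with $t=1$.

A site $z\notin V^{+r}$ is visited only if $y=z$. For each of the polynomially many other sites $z$, define
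$$\phi=\sum_{k\ge0}(1-\varepsilon/2)^{-k}Q_r^k\phi_0,\qquad\phi_0(x)=e^{-|x-z|/\rho}.$$
This is an $r$-weight. It varies by a factor at most $e$ over distance $\rho$, and $\sum_y\phi(y)\le C\rho^d/\varepsilon$.

Let $\Phi_i$ be the sum of $\langle\gamma,\phi\rangle$ over the particles in flight after the $i$-th $\ell$-piece, where $\gamma$ is the landing law of the particle. Given the record of a piece started at $y$, the conditional mean of what it adds to $\Phi$ is
$$g=\varepsilon_\ell^{-1}\sum(Q_r-Q_\ell)\phi(x),$$
where the sum is over the jumps set aside and $x$ is their origin. On small pieces, $g\le CJ\varepsilon_\ell^{-1}\phi(y)$. By the identity in (2),
$$\bar E_y\,g\le(1-\varepsilon/2)\bar E_y\langle\phi,v\rangle-\big(\bar E_y\langle\phi,v\rangle-\phi(y)\big)\le(1-\varepsilon/2)\phi(y).$$

Set $\Phi_i=0$ from the first violation of the conditions defining $\mathcal T_\eta$. Apply (5) to $g\mathbf 1_{\text{small}}$, noting that $CJ\varepsilon_\ell^{-1}\ell^{-d/6}\le\varepsilon/4$. It follows that each piece with landing law $\gamma$ lowers $\Phi$ by at least $\frac\varepsilon4\langle\gamma,\phi\rangle$ in conditional mean. Hence the starting sites $y_i$ of the pieces satisfy
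$$E_{\eta,y}\Big[\sum_i\phi(y_i);\mathcal T_\eta\Big]\le\phi(y)+\frac4\varepsilon E_{\eta,y}\Phi_1\le CJ\varepsilon^{-2}\phi(y).$$
A small piece that visits $z$ has $\phi(y_i)\ge1/e$. Summing over $y$, we obtain
$$\sum_yP_{\eta,y}[\mathcal T_\eta,\ z\text{ is visited}]\le CJ\varepsilon^{-3}\rho^d\le r^{d/4}.$$
This proves (III$_r$) and completes the induction. ∎

We end with the limits of the method. The polynomial tail provides a way to dissipate particles that hardly affects the local state, since a particle making a very long jump would rarely have come back. Nearest-neighbor walks offer no such mechanism, and their exponent remains open. The bound $\alpha\le2+\kappa$ keeps the windows narrow enough for the count in Lemma 5. We expect Theorems 3 and 4 to hold for all $L$ whenever $d>2\min\{\alpha,2\}$.

We have not identified the density of $\nu$ with the fixation threshold of the conservative system. Nor have we treated the power laws for the density of active particles predicted in [CRS14], which are not determined by the Abelian structure.
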